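\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\eps}{\epsilon}
\newcommand{\vr}{\varrho}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sys}{\operatorname{sys}}

\title{Polynomial Mixing for Geodesic Flows \\ on Analytic Rank One Manifolds \\ and for the Weil--Petersson Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the geodesic flow on every closed real analytic rank one manifold of nonpositive curvature mixes at a polynomial rate, and that so does the Weil--Petersson geodesic flow on every moduli space of Riemann surfaces. The results are for Liouville measure and H\"older observables, and they cover correlations of all orders. The proof is a quantitative form of the Hopf argument. It needs neither an inducing scheme nor a hypothesis on approximate eigenfunctions.
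\end{abstract}

\section{Introduction}

By the work of Dolgopyat~\cite{Dol} and Liverani~\cite{Liv}, the geodesic flow on a closed manifold of negative curvature mixes exponentially. Once the curvature is allowed to vanish, or to tend to zero, the flow is in general at best nonuniformly hyperbolic. One would like to know whether a rate of mixing survives.

There is a precise theory of slowly mixing systems, going back to Young~\cite{Young}. It handles neutral directions: see Melbourne and Terhesiu~\cite{MT} for toral extensions, and B\'alint, Butterley and Melbourne~\cite{BBM} for flows. These results take two inputs, namely a Gibbs--Markov inducing scheme with known return time tails, and the absence of approximate eigenfunctions. For geodesic flows the first input calls for a detailed description of the orbits that see little curvature, and this is available only in special cases.

Here we obtain polynomial rates without either input. The main applications are to all closed real analytic rank one manifolds, in any dimension, and to the Weil--Petersson metric on all moduli spaces.

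\subsection{Existing results for nonuniformly hyperbolic geodesic flows}

A closed manifold of nonpositive curvature has \emph{rank one} if some geodesic carries no nonzero parallel normal Jacobi field. The flow is ergodic and mixing on the set of such geodesics~\cite{Pesin,BB,Burns}, and this set has full Liouville measure when the metric is real analytic. Lima, Matheus and Melbourne~\cite{LMM} obtained polynomial decay of correlations, with explicit exponents, for a class of surfaces. In their setting the curvature vanishes only along one closed geodesic, near which the surface is a surface of revolution with prescribed profile.

The Weil--Petersson metric on the moduli space $\mathcal M_{g,n}$ is incomplete and negatively curved, and its curvature is unbounded. Burns, Masur and Wilkinson~\cite{BMW} proved that its geodesic flow is ergodic and mixing. With Matheus, they showed that mixing is exponential when $3g-3+n=1$~\cite{BMMW2}, and is no faster than polynomial when $3g-3+n>1$~\cite{BMMW1}.

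To our knowledge, no rate of decay of correlations has been proved for the Weil--Petersson flow with $3g-3+n>1$, or for general analytic rank one manifolds, even in dimension two.

\subsection{Manifolds of nonpositive curvature}

\paragraph{Set up}
Let $N$ be a connected $C^\infty$ Riemannian manifold of dimension $m+1\ge2$, with finite volume and nonpositive sectional curvature. It need not be complete. Let $\pi:M\to N$ be the unit tangent bundle, with the Sasaki metric and the Liouville probability measure $\mu$. Write $\phi_t$ for the geodesic flow and $\gamma_x(t)=\pi\phi_tx$. For $x\in M$ and $e\perp x$, set
\[
K_x(e)=-\langle R(e,x)x,e\rangle\ge0 .
\]
Functions on $N$ are also viewed as functions on $M$.

We suppose that there are constants $A\ge2$, $C_0\ge1$ and a $1$-Lipschitz function $\vr:N\to(0,1]$ with the following properties.
\begin{itemize}
\item[(i)] The universal cover $\tilde N$ is CAT(0). In particular, any two of its points are joined by a unique geodesic.
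\item[(ii)] For $s>0$, the set $\{\vr\ge s\}$ is compact and $\mu(\vr<s)\le C_0s^4$. The injectivity radius is at least $\vr^A/C_0$, and $\|\nabla^jR\|\le C_0\vr^{-2-j}$ for $j=0,1,2$.
\item[(iii)] Any two points of $\{\vr\ge s\}$ are joined by a path of length at most $C_0$ in $\{\vr\ge s/C_0\}$.
\end{itemize}
When $N$ is closed, these hold with $\vr\equiv1$. The last condition limits the degeneracy of the curvature. Define
\[
h(x)=\min_E\int_0^{\vr(x)/4}K_{\phi_sx}(E(s))\,ds,
\qquad
M_L=\{\vr\ge1/L,\ h\ge1/L\}\subset M,
\]
where $E$ runs over the parallel unit normal fields along $\gamma_x$. A \emph{random great circle} is the curve $x_\theta=e_1\cos\theta+e_2\sin\theta$, where $(e_1,e_2)$ is a uniformly distributed orthonormal pair at a point of $N$ chosen according to volume. Each $x_\theta$ has law $\mu$.
\begin{itemize}
\item[(iv)] For $L\ge1$, a random great circle lies in $M_L$ with probability at least $1-C_0L^{-1/A}$.
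\end{itemize}
In particular, $\mu(M\setminus M_L)\le C_0L^{-1/A}$.

\subsection*{Mixing results}

For $\eta\in(0,1]$ and $v:M\to\R$, let $\|v\|_\eta=|v|_\infty+\sup_{x\ne y}|v(x)-v(y)|/d(x,y)^\eta$.

\begin{defn}
The flow is \emph{polynomially mixing of all orders} if for each $\eta\in(0,1]$ there is $\alpha>0$ with the following property. For each $k\ge1$ there is $C>0$ such that
\[
\Bigl|\int\prod_{i=0}^kv_i\circ\phi_{t_i}\,d\mu-\prod_{i=0}^k\int v_i\,d\mu\Bigr|
\le C\Bigl(\min_{0\le i<k}(t_{i+1}-t_i)\Bigr)^{-\alpha}\prod_{i=0}^k\|v_i\|_\eta
\]
for all $t_0<\dots<t_k$ and all $v_0,\dots,v_k$.
\end{defn}

The case $k=1$ says that correlations decay like $O(t^{-\alpha})$.

\begin{thm}\label{thm-main}
Under conditions (i)--(iv), the geodesic flow is polynomially mixing of all orders.
\end{thm}

\begin{rmk}
The exponent $\alpha$ given by the proof is small. In particular we do not recover the exponents of~\cite{LMM}, and we do not prove that correlations are summable. By~\cite{BMMW1} and Theorem~\ref{thm-WP} below, the polynomial bound in Theorem~\ref{thm-main} cannot be replaced by a superpolynomial one.
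\end{rmk}

\paragraph{Strategy of the proof}
The basic operation is to exchange the initial endpoints of two long geodesic segments that are close at time zero. We use it twice.

First, it shows that the past and the future are almost independent given a suitable partition. Correlations can then be computed by iterating a Markov operator. The $L^2$ norms of the iterates decrease, so at some step they hardly change. This produces a function of the distant future that is almost equal to a function of the distant past.

Second, it shows that any such function is almost constant, after a short average along the flow. This statement takes the place of the hypothesis on approximate eigenfunctions in~\cite{MT}. To prove it we travel round a great circle in steps of size $r$. There are about $1/r$ steps, so each must fail with probability $O(r^{1+c})$ for some $c>0$. Getting an exponent above $1$ is the main difficulty. It rests on a distortion estimate (Lemma~\ref{lem-det}) which is linear in the time spent without contraction, even if other directions are strongly hyperbolic during that time.

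Several ingredients have precedents. Markov approximations come from~\cite{BSC,Chernov}. Qualitative proofs of mixing by the Hopf argument are in~\cite{Babillot,Coudene}, and exchanging endpoints underlies the cross ratio of~\cite{Otal}. Lemma~\ref{lem-tail} is modelled on the tail bound of Sinai and Chernov~\cite{SC}. Measuring hyperbolicity by the least principal curvature of spheres follows~\cite{BCFT}.

\subsection{Examples}

\begin{thm}\label{thm-an}
The geodesic flow on a closed connected real analytic rank one manifold of nonpositive curvature and dimension at least two is polynomially mixing of all orders.
\end{thm}

\begin{thm}\label{thm-WP}
Let $3g-3+n\ge1$. The Weil--Petersson geodesic flow on the unit tangent bundle of $\mathcal M_{g,n}$ is polynomially mixing of all orders.
\end{thm}

The observables in Theorem~\ref{thm-WP} need not have compact support. Both theorems are proved by checking (i)--(iv), which is done in Appendices~\ref{app-an} and~\ref{app-WP}.

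\vspace{1ex}
Section~\ref{sec-red} deduces Theorem~\ref{thm-main} from two statements, Theorems~\ref{thm-S1} and~\ref{thm-S2}. Section~\ref{sec-J} collects facts on Jacobi fields. Sections~\ref{sec-dist}, \ref{sec-swap} and~\ref{sec-tail} treat distortion, the exchange of endpoints, and the measure of the exceptional sets. The proofs of Theorems~\ref{thm-S1} and~\ref{thm-S2} occupy Sections~\ref{sec-S1} and~\ref{sec-S2}.

\paragraph{Notation}
Positive constants $C,c$, and those implied by $O(\cdot)$ and $\ll$, may depend on $N$, $\eta$, $k$ and on exponents already fixed. They do not depend on the parameters $t,L,\Lambda,r$ below. The parameters $t$ and $L$ are always sufficiently large. Geometric constructions take place in $\tilde N$ and its unit tangent bundle $\tilde M$, and lifted objects keep their names.

\section{Reduction to functions of the past and the future}\label{sec-red}

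Assume (i)--(iv) and fix $\eta$ and $k$. Given $t$, set
\[
n=t^{1/2},\qquad P=A+7,\qquad \eps_0=t^{-P},\qquad \eps_1=t^{-2P}.
\]
Let $\Omega$ be the set of $x$ such that $\phi_sx$ is defined and $\vr(\phi_sx)\ge1/t$ for $|s|\le4t$. An orbit that starts in $\{\vr\ge2/t\}$ and violates this spends time at least $1/t$ in $\{\vr<2/t\}$. The expected time spent there is $O(t\cdot t^{-4})$. Hence
\begin{equation}\label{eq-Omega}
\mu(M\setminus\Omega)\ll t^{-2}.
\end{equation}
In particular, almost every orbit is defined for all time.

\begin{rmk}\label{rmk-loc}
Let $s\le c\vr(p)^A$. By (ii), normal coordinates and radial parallel transport identify $\pi^{-1}B(p,s)$ with the product of a Euclidean ball and $S^m$, with uniformly bounded bi-Lipschitz constant. So at these scales, volumes and packing numbers of balls are Euclidean up to constants.
\end{rmk}

For $i=0,1$, choose a countable Borel partition $\cP_i$ of $M$ into sets whose diameters are at most $\eps_i$ and are small compared with the injectivity radius, such that
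\begin{equation}\label{eq-pad}
\mu\{x:\ \bar B(x,\eps_i/t)\not\subset\cP_i(x)\}\ll1/t .
\end{equation}
To construct it, take a maximal $\eps_i/4$-separated set $\{y_j\}$ in $\{\vr\ge1/t\}\subset M$ and a radius $u\in[\eps_i/4,\eps_i/2]$. Use the sets $B(y_j,u)\setminus\bigcup_{l<j}B(y_l,u)$, and divide the rest of $M$ into small pieces. A point $x$ with $\vr(x)\ge1/t$ is counted in~\eqref{eq-pad} only if $|d(x,y_j)-u|\le\eps_i/t$ for one of $O(1)$ nearby centres. So~\eqref{eq-pad} holds on average over $u$, and hence for some $u$.

Lift these partitions to $\tilde M$, each element lifting to disjoint isometric copies. A \emph{cell} is a set of the form $\{x\in P_1:\phi_{-n}x\in P_0\}$, where $P_i$ is an element of the lift of $\cP_i$. Cells project injectively to $M$, and their projections form a countable partition $\cC$ modulo null sets. Let $\Pi$ denote conditional expectation with respect to $\cC$.

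Call $x$ \emph{interior} if $\bar B(x,\eps_1/t)\subset\cP_1(x)$ and $\bar B(\phi_{-n}x,\eps_0/t)\subset\cP_0(\phi_{-n}x)$. By~\eqref{eq-pad}, the points that are not interior have measure $O(1/t)$.

A \emph{future observable} is a product of at most $k$ functions $v\circ\phi_s$ with $\|v\|_\eta\le1$ and $s\in[0,t]$. A \emph{past observable} is defined in the same way with $s\in[-t,0]$.

\begin{thm}\label{thm-S1}
Let $\beta=\min\{\eta,1/(16A)\}$. Suppose that $g$ is a future observable, or that $g=f\circ\phi_{3n}$ where $f$ is $\cC$-measurable and $|f|\le1$. Then for every past observable $W$,
\[
\int gW\,d\mu=\int(\Pi g)\,W\,d\mu+O(t^{-\beta}).
\]
\end{thm}

\begin{thm}\label{thm-S2}
For each $\beta'>0$ there is $\alpha>0$, independent of $k$, with the following property. Let $f^\pm$ be $\cC$-measurable with $|f^\pm|\le1$, and set $g^+=f^+\circ\phi_{2n}$, $g^-=f^-\circ\phi_{-n}$. If $|g^+-g^-|_1\le t^{-\beta'}$, then for every past observable $W$,
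\[
\int g^+W\,d\mu=\int g^+\,d\mu\int W\,d\mu+O(t^{-\alpha}).
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We may suppose that $\|v_i\|_\eta\le1$ and that $t=t_k-t_0$ is large. Choose $j$ with $T=t_{j+1}-t_j\ge t/k$, and set
\[
V=\prod_{i>j}v_i\circ\phi_{t_i-t_{j+1}},\qquad
W_s=\prod_{i\le j}v_i\circ\phi_{t_i-t_j-s}\quad(0\le s\le T).
\]
Then $V$ is a future observable and each $W_s$ is a past observable. The integral to be estimated is $\int VW_T\,d\mu$.

Define $f_0=\Pi V$ and $f_{i+1}=\Pi(f_i\circ\phi_{3n})$. Thus $|f_i|\le1$ and $\int f_i\,d\mu=\int V\,d\mu$. Let $I=\lceil t^{\beta/2}\rceil$, so that $3nI\le T$. Since $\int f_iW_s\,d\mu=\int f_i\circ\phi_{3n}\,W_{s-3n}\,d\mu$, repeated use of Theorem~\ref{thm-S1} gives
\[
\int VW_T\,d\mu=\int f_i\circ\phi_{2n}\,W_{T-3ni-2n}\,d\mu+O(t^{-\beta/2}),\qquad 0\le i<I.
\]
As $\Pi$ is an orthogonal projection, $|f_i\circ\phi_{3n}-f_{i+1}|_2^2=|f_i|_2^2-|f_{i+1}|_2^2$. This is at most $1/I$ for some $i<I$. Apply Theorem~\ref{thm-S2} with $f^+=f_i$, $f^-=f_{i+1}$ and $\beta'=\beta/4$. After decreasing $\alpha$, we obtain
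\[
\int VW_T\,d\mu=\int V\,d\mu\int W_0\,d\mu+O(t^{-\alpha}).
\]
Each of $V$ and $W_0$ has at most $k$ factors, so induction on $k$ finishes the proof.
\end{proof}

\section{Jacobi fields and spheres}\label{sec-J}

In a parallel frame along a geodesic, the form $K$ is a family of nonnegative symmetric $m\times m$ matrices, and normal Jacobi fields satisfy $J''=KJ$. The function $|J|$ is convex. If $J$ comes from a family $\gamma_u$ of unit speed geodesics, then the curve $u\mapsto\dot\gamma_u(s)$ in $M$ has speed $(|J(s)|^2+|J'(s)|^2)^{1/2}$.

Suppose that $\gamma_x$ is defined on $[0,b]$. For $e\perp x$ set $S_b(x)e=-J'(0)$, where $J(0)=e$ and $J(b)=0$. This is the Hessian of $d(\gamma_x(b),\cdot)$ at $\pi x$, restricted to $x^\perp$. Recall that
\begin{equation}\label{eq-var}
\langle S_b(x)e,e\rangle=\min\Bigl\{\int_0^b\bigl(|\xi'|^2+K(\xi)\bigr)\,ds:\ \xi(0)=e,\ \xi(b)=0\Bigr\}.
\end{equation}
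The minimum is attained at $J$, and $|J|\le|e|$ on $[0,b]$.

\begin{prop}\label{prop-S}
\begin{itemize}
\item[(a)] $b^{-1}\le S_b(x)\le C(b^{-1}+\vr(x)^{-1})$.
\item[(b)] Let $b,b'\ge\ell$, and let $K,\hat K$ be the curvature matrices along $\gamma_x,\gamma_y$ in parallel orthonormal frames. In these frames,
\[
\|S_b(x)-S_{b'}(y)\|\le\frac2\ell+\int_0^\ell\|K-\hat K\|\,ds .
\]
\item[(c)] If $x\in M_L$ and $d(x,y)\le L^{-4}$, then $y\in M_{2L}$ and $S_b(y)\ge L^{-2}$ for all $b$.
\end{itemize}
\end{prop}

\begin{proof}
(a) For the lower bound, drop $K$ in~\eqref{eq-var}. For the upper bound, use a parallel field cut off linearly on $[0,\min\{b,\vr(x)/2\}]$.

(b) Extension by zero gives $S_b\le S_\ell$. Let $J$ be the minimiser for $S_b$, and use $\xi=(1-s/\ell)J$ in the problem for $S_\ell$. The integrand equals $\ell^{-2}|J|^2+((1-s/\ell)^2\langle J,J'\rangle)'$, so $S_\ell\le S_b+1/\ell$. Finally, using the minimiser for each of $S_\ell(x)$, $S_\ell(y)$ as a test field for the other gives $\|S_\ell(x)-S_\ell(y)\|\le\int_0^\ell\|K-\hat K\|$.

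(c) Rescale lengths by $1/\vr(x)$. By (ii), $R$ and $\nabla R$ become uniformly bounded on the ball of radius $\frac12$ about $\pi x$. Geodesics and parallel fields in this ball then depend on their initial data in a uniformly Lipschitz way. Scaling back, $h$ has local Lipschitz constant $O(\vr^{-2})$. Hence $y\in M_{2L}$.

If $b\le1$, the bound on $S_b(y)$ follows from (a). Otherwise let $|e|=1$ and $\mathcal E=\langle S_b(y)e,e\rangle$. Let $E$ be the parallel field with $E(0)=e$, and put $\ell=\vr(y)/4$. The minimiser satisfies $|J-E|^2\le\ell\mathcal E$ on $[0,\ell]$. Therefore
\[
\frac1{2L}\le\int_0^\ell K(E)\le2\int_0^\ell K(J)+2\int_0^\ell K(J-E)\ll\mathcal E .\qedhere
\]
\end{proof}

The next estimate is Glaeser's inequality~\cite{Glaeser} for the nonnegative function $K_x(e)$.

\begin{prop}\label{prop-Gl}
Along a curve of orthonormal pairs $(x,e)$ with base point $p$, the function $K_x(e)^{1/2}$ changes at a rate at most $C\vr^{-2}(|\dot p|+\vr|\nabla x|+\vr|\nabla e|)$. Here $\nabla$ is the covariant derivative along the curve.
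\end{prop}

\begin{proof}
Write $f(u)=K_x(e)$, and normalise the expression in brackets to be $1$ at $u=0$. It suffices to show that $|f'(0)|\ll\vr^{-2}f(0)^{1/2}$. Since $f'(0)$ depends only on the initial velocity, we may suppose that $p$ moves along a geodesic, and that in a parallel frame the pair moves by a one-parameter group of rotations of speed $O(1/\vr)$. By (ii), $0\le f\ll\vr^{-2}$ and $|f''|\ll\vr^{-4}$ for $|u|\le\vr/2$. So $0\le f(0)+f'(0)u+C\vr^{-4}u^2$ on this interval. Take $u=\pm c\vr^2f(0)^{1/2}$. (If $f(0)=0$, then $f'(0)=0$.)
\end{proof}

For distinct $p,q\in\tilde N$, let $\cJ(p,q)=\det Y(d(p,q))$, where $Y''=KY$, $Y(0)=0$, $Y'(0)=I$ along the geodesic from $p$ to $q$. This is the volume density at $q$ in polar coordinates about $p$. The Wronskian of the two matrix solutions that vanish at $p$ and at $q$ is constant. Evaluating it at the endpoints shows that $\cJ$ is symmetric. Evaluating it at an intermediate point gives, for $p=\gamma_x(-a)$ and $q=\gamma_x(b)$,
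\begin{equation}\label{eq-glue}
\cJ(p,q)=\cJ(p,\pi x)\,\cJ(\pi x,q)\,\det\bigl(S_a(-x)+S_b(x)\bigr).
\end{equation}

\section{Distortion estimates}\label{sec-dist}

\subsection{Perturbations of the Jacobi equation}

\begin{lemma}\label{lem-det}
Let $K,\tilde K,B$ be smooth families of $m\times m$ matrices on $[0,b]$, with $K,\tilde K$ symmetric and nonnegative and $B$ antisymmetric. Suppose that there is a continuous function $\zeta$ on $[0,b]$ such that
\begin{equation}\label{eq-zeta}
\|B\|\le\zeta,\qquad |\tilde K(e)^{1/2}-K(e)^{1/2}|\le\zeta\quad\text{for all unit vectors }e .
\end{equation}
Let $Y''=KY$ and $(\frac d{ds}+B)^2\tilde Y=\tilde K\tilde Y$, both solutions having value $0$ and derivative $I$ at $s=0$. Then for every positive nonincreasing function $\omega$,
\[
\log\frac{\det\tilde Y(b)}{\det Y(b)}\le C(\Xi^{1/2}+\Xi),\qquad
\Xi=\int_0^b\omega\,ds\int_0^b\frac{\zeta^2}{\omega}\,ds ,
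\]
where $C$ depends only on $m$.
\end{lemma}

\begin{proof}
The matrices $U=Y'Y^{-1}$ and $\tilde U=(\tilde Y'+B\tilde Y)\tilde Y^{-1}$ are symmetric, equal $I/s+O(s)$ near $0$, and satisfy
\[
U'+U^2=K,\qquad \tilde U'+\tilde U^2+[B,\tilde U]=\tilde K .
\]
With $Z=\tilde U-U$, the quantity to be bounded is $\int_0^b\tr Z$.

Let $S$ be the solution of $S'=S^2-K$ associated with the Jacobi fields that vanish at $b$. Put $G=(U+S)^{-1}$ and $D=U-S$. Since $U\ge1/s$ and $S\ge1/(b-s)$, we have $0<G\le\min\{s,b-s\}$. The Riccati equations give
\begin{equation}\label{eq-GD}
G'=UG+GU-I=\tfrac12(DG+GD),\qquad D'=2K-\tfrac12(G^{-2}+D^2).
\end{equation}
It follows that
\[
(\tr GZ)'=-\tr Z+\tr G\bigl(\tilde K-K-[B,U]-Z^2-[B,Z]\bigr).
\]
Now $GZ$ vanishes at both endpoints. Also
\[
Z^2+[B,Z]=(Z+B)(Z+B)^T-B^TB,\qquad \tr G[B,U]=\tfrac12\tr B[D,G].
\]
Hence
\[
\int_0^b\tr Z\le\int_0^b\Bigl(\tr G(\tilde K-K)+\tr GB^TB-\tfrac12\tr B[D,G]\Bigr).
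\]
In an orthonormal basis $e_i$ of eigenvectors of $G$, with eigenvalues $g_i$, condition~\eqref{eq-zeta} gives $\tr G(\tilde K-K)\le\sum_ig_i(2\zeta K(e_i)^{1/2}+\zeta^2)$. Setting $\Theta^2=\tr KG^2+\tr D^2G^2$, we obtain
\begin{equation}\label{eq-trZ}
\int_0^b\tr Z\le C\int_0^b(\zeta\Theta+s\zeta^2)\,ds .
\end{equation}

The point is that $\Theta$ is bounded on average, however large $G$ may be. Let $\psi=\tr G^2+ms^2/2$. By~\eqref{eq-GD}, $\psi'=2\tr DG^2+ms$ and
\[
\psi''=4\tr KG^2+\tr D^2G^2+2\tr DGDG\ge\Theta^2 .
\]
(For $m=1$ this is the classical identity for the diagonal of a Green function.) Thus $\psi$ is convex, $0\le\psi\le\frac32ms^2$, $\psi'(0)=0$ and $\psi'(b)=mb$. If $s\le b/2$ then $\psi'(s)\le\psi(2s)/s\le6ms$, and otherwise $\psi'(s)\le mb\le2ms$. So $\int_0^s\Theta^2\le6ms$ for all $s$.

As $\omega$ is nonincreasing, $\int_0^b\omega\Theta^2\le6m\int_0^b\omega$ and $s\omega(s)\le\int_0^b\omega$. By the Cauchy--Schwarz inequality, the two terms in~\eqref{eq-trZ} are $O(\Xi^{1/2})$ and $O(\Xi)$.
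\end{proof}

\subsection{Geodesics with a common endpoint}

Fix two levels $L\le\Lambda$, and define
\begin{gather*}
\lambda=\max\{L^{-2}1_{M_L},\ \Lambda^{-2}1_{M_\Lambda}\},\qquad
\omega_x(s)=\exp\Bigl(-\int_0^s\lambda(\phi_ux)\,du\Bigr),\\
Q(x)=\int_0^{3t}\omega_x(s)\,ds\int_0^{3t}\omega_x(s)\vr(\phi_sx)^{-4}\,ds .
\end{gather*}
Since $\lambda\le1$ and $\vr$ is $1$-Lipschitz, $Q(x)\ge c\,\omega_x(s)\vr(\phi_sx)^{-3}$ for $s\in[0,3t]$. We can therefore fix $c_0\in(0,1)$ so that $r^2Q(x)\le c_0$ implies
\begin{equation}\label{eq-room}
r\omega_x(s)\le\vr(\phi_sx)/10\quad\text{for }0\le s\le3t .
\end{equation}

\begin{defn}
Let $0<r\le\Lambda^{-6}$. A vector $x$ is \emph{$r$-good} if $x\in M_L$, its orbit is defined for all time, and $r^2Q(x)\le c_0$.
\end{defn}

\begin{prop}\label{prop-stable}
Let $x\in\tilde M$ be $r$-good and let $2\le b\le3t$. Suppose that $\gamma_y(b)=\gamma_x(b)=q$ and $d(\pi x,\pi y)\le r$. Then:
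\begin{itemize}
\item[(a)] $d(\phi_sx,\phi_sy)\ll r\omega_x(s)\vr(\phi_sx)^{-1}$ for $0\le s\le b$.
\item[(b)] Let $K$ be the curvature matrix along $\gamma_x$ in a parallel frame. There is an orthonormal normal frame along $\gamma_y$ whose connection matrix $B$ and curvature matrix $\tilde K$ satisfy~\eqref{eq-zeta} with $\zeta(s)=Cr\omega_x(s)\vr(\phi_sx)^{-2}$.
\item[(c)] $\log\cJ(\pi y,q)\le\log\cJ(\pi x,q)+CrQ(x)^{1/2}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $p(u)$, $0\le u\le\ell\le r$, be the unit speed geodesic from $\pi x$ to $\pi y$. Let $\gamma_u$ be the unit speed geodesic through $p(u)$ with $\gamma_u(b)=q$. By convexity it passes $p(u)$ at a time in $[0,r]$, and by~\eqref{eq-room} it is defined on $[0,b]$. The field $J_u=\partial_u\gamma_u$ is a normal Jacobi field vanishing at $b$. It has length at most $1$ at $p(u)$. Proposition~\ref{prop-S}(a) gives $|J_u(0)|\le e^{Cr/\vr(x)}\ll1$, and so $|J_u|\ll1$ on $[0,b]$.

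We claim that $S_{b-s}(\dot\gamma_u(s))\ge\lambda(\phi_sx)$. This follows from Proposition~\ref{prop-S}(a) if $s\ge b-1$ or $\phi_sx\notin M_\Lambda$. Otherwise $\vr\ge1/(2\Lambda)$ on the curve $u\mapsto\gamma_u(s)$, so $|J_u'(s)|\ll\Lambda$. Then $d(\dot\gamma_u(s),\phi_sx)\le C\Lambda r\le\Lambda^{-4}$, and the claim follows from Proposition~\ref{prop-S}(c).

Hence $|J_u(s)|\le|J_u(0)|\,\omega_x(s)$. Decreasing $c_0$ once and for all, we have $|J_u(0)|\le2$. By~\eqref{eq-room}, $\vr(\gamma_u(s))$ is then comparable to $\vr(\phi_sx)$. For $s\ge b-1$, convexity also gives $|J_u(s)|\le(b-s)|J_u(b-1)|$. So Proposition~\ref{prop-S}(a) yields
\begin{equation}\label{eq-JJ}
|J_u(s)|+\vr(\phi_sx)|J_u'(s)|\ll\omega_x(s),\qquad 0\le s\le b .
\end{equation}
Integration in $u$ proves (a).

Extend the parallel frame along $\gamma_x$ to orthonormal normal frames $E_i(s,u)$ along $\gamma_u$ by solving $\nabla_uE_i=-\langle E_i,J_u'\rangle\dot\gamma_u$. Since $\dot\gamma_u$ is parallel in $s$,
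\[
\partial_u\langle\nabla_sE_i,E_j\rangle=\langle R(J_u,\dot\gamma_u)E_i,E_j\rangle .
\]
By (ii) and~\eqref{eq-JJ}, this gives the bound on $B$. Proposition~\ref{prop-Gl} and~\eqref{eq-JJ} give the bound on $\tilde K$, proving (b).

Finally, apply Lemma~\ref{lem-det} with $\omega=\omega_x$. Here $\Xi\ll r^2Q(x)\le1$, and (c) follows.
\end{proof}

\section{Exchanging endpoints}\label{sec-swap}

A \emph{marked segment} is a triple $(x,a,b)$ with $x\in\tilde M$ and $a,b>0$, such that the endpoints $p=\gamma_x(-a)$ and $q=\gamma_x(b)$ are defined. By (i), it is determined by $(p,q,b)$. Polar coordinates about $p$ and the invariance of $\mu$ show that the measure $d\nu=d\mu(x)\,da\,db$ is given by
\begin{equation}\label{eq-nu}
d\nu=\text{const}\cdot\cJ(p,q)^{-1}\,dp\,dq\,db .
\end{equation}

The \emph{exchange} sends a pair $(p,q,b)$, $(p',q',b')$ with marked vectors $x,x'$ to the pair $(p',q,b)$, $(p,q',b')$. It is defined when $d(p',q)>b$ and $d(p,q')>b'$. It is injective and commutes with deck transformations. Denote the new marked vectors by $z,z'$, and put
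\[
\tau=a'+b-d(p',q).
\]
Thus $z$ and $x$ reach $q$ at the same time $b$, while $\phi_\tau z$ and $x'$ leave $p'$ at the same time $-a'$. Define
\[
\cR=\frac{\cJ(p',q)\cJ(p,q')}{\cJ(p,q)\cJ(p',q')} .
\]

\begin{rmk}\label{rmk-push}
Suppose that $\cR\le\cR_0$ on a set of pairs. By~\eqref{eq-nu}, the exchange sends the restriction of $\nu\times\nu$ to this set to a measure bounded by $\cR_0\,\nu\times\nu$. For this reason we need only upper bounds on $\cR$.
\end{rmk}

Write $\Delta(x)$ for the determinant in~\eqref{eq-glue}. Define $\Delta(x')$, $\Delta(z)$, $\Delta(z')$ in the same way, each with its own endpoints.

\begin{prop}\label{prop-swap}
Suppose that $d(x,x')\le r$, that the four vectors $\pm x,\pm x'$ are $L^4r$-good, and that $a,b,a',b'\in[t+1,2t]$. Then the exchange is defined, and:
\begin{itemize}
\item[(a)] $d(\pi z,\pi x)\le L^4r$ and $d(\pi\phi_\tau z,\pi x')\le L^4r$.
\item[(b)] $|\tau|\le L^5r^2+d(\pi x,\pi x')\le2r$.
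\item[(c)] With $Q_*$ the largest of the values $Q(\pm x)$, $Q(\pm x')$,
\[
\cR\le\exp\bigl(CL^4rQ_*^{1/2}\bigr)\frac{\Delta(z)\Delta(z')}{\Delta(x)\Delta(x')}\ll L^{6m}.
\]
\end{itemize}
\end{prop}

\begin{proof}
The definition of goodness gives $r\le L^{-10}$. The gradient of $d(q,\cdot)$ at $\pi x$ is $-x$, and the gradient of $d(p',\cdot)$ at $\pi x'$ is $x'$. Both Hessians are $O(L)$ near $\pi x$. So the sum of the two gradients at $\pi x$ has length $\theta\ll Lr$. In particular the angle at $\pi x$ between $p'$ and $q$ is obtuse, and $d(p',q)>b$ by (i). By symmetry, the exchange is defined.

Consider the unit speed geodesic from $\pi x$ to $\pi z$, of length $\ell$. Let $f_1(u)$ and $f_2(u)$ be the distances from its points to $p'$ and to $q$. These functions are convex, $f_2(\ell)=f_2(0)$, and $f_1(\ell)\le f_1(0)$ by the triangle inequality. If $\ell>0$, it follows that $f_1'(0)$ and $f_2'(0)$ are nonpositive. Their sum is at least $-\theta$, so both lie in $[-\theta,0]$.

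For $u\le u_0=\min\{\ell,L^{-6}\}$, the unit vector pointing to $q$ is within $L^{-4}$ of $x$, and $|f_2'|\le\frac12$. Hence $f_2''\ge\frac12L^{-2}$ by Proposition~\ref{prop-S}(c). Since $f_2(u_0)\le f_2(0)$, we get $u_0\le4L^2\theta<L^{-6}$. Therefore $\ell\ll L^3r$. Moreover
\[
\tau=a'-f_1(\ell),\qquad |a'-f_1(0)|\le d(\pi x,\pi x'),\qquad 0\le f_1(0)-f_1(\ell)\le\theta\ell .
\]
This proves (a) and (b).

By (a), Proposition~\ref{prop-stable} applies to the pairs $(x,z)$ and $(-x',-\phi_\tau z)$. It bounds $\cJ(\pi z,q)/\cJ(\pi x,q)$ and $\cJ(p',\pi\phi_\tau z)/\cJ(p',\pi x')$ by $\exp(CL^4rQ_*^{1/2})$. Replacing $\phi_\tau z$ by $z$ changes $\log\cJ(p',\cdot)$ by $O(Lr)$, by Proposition~\ref{prop-S}(a). The same estimates hold for $z'$. Applying~\eqref{eq-glue} to all four segments gives the first inequality in (c). The second holds because $\Delta(z),\Delta(z')\ll L^m$ and $\Delta(x),\Delta(x')\ge L^{-2m}$.
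\end{proof}

\section{Tail estimates}\label{sec-tail}

We use the following form of Kac's lemma. For measurable $\chi,\psi\ge0$ on $M$, with $\chi$ bounded,
\begin{equation}\label{eq-Kac}
\int_M\chi(x)\int_0^\infty\exp\Bigl(-\int_0^s\chi(\phi_ux)\,du\Bigr)\psi(\phi_sx)\,ds\,d\mu(x)\le\int_M\psi\,d\mu .
\end{equation}
Indeed, after the substitution $y=\phi_sx$, the factor multiplying $\psi(y)$ is the integral over $s\ge0$ of $-\frac d{ds}\exp(-\int_{-s}^0\chi(\phi_uy)\,du)$. This is at most $1$.

\begin{prop}\label{prop-omega}
$\mu\{x\in M_L:\ \omega_x(n)>t^{-4P}\}\ll L^2n^{-1}\log t$.
\end{prop}

\begin{proof}
Use~\eqref{eq-Kac} with $\chi=\lambda/(4P\log t)$ and $\psi=1$. On the set in question, $\lambda=L^{-2}$ and the inner integral is at least $n/e$.
\end{proof}

The second level $\Lambda$ is there to give an exponent greater than $1$ in the next estimate.

\begin{lemma}\label{lem-tail}
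Let $\kappa=1/(12A)$. Suppose that $r\le L^{-6}$ and take $\Lambda=r^{-1/6}$. Then
\[
\mu\{x\in M_L\cap\Omega:\ x\text{ is not $r$-good}\}\ll L^2r^{1+\kappa}\log t .
\]
\end{lemma}

\begin{proof}
Let $I(x)=\int_0^\infty\omega_x(s)\,ds$ and $H=r^{-1+\kappa}$. By~\eqref{eq-Kac}, $\int\lambda I\,d\mu\le1$. Together with (iv), this gives
\[
\mu(I>H)\le\mu(M\setminus M_\Lambda)+\Lambda^2/H\ll r^{2\kappa}.
\]
Suppose that $I(x)>2H$, and define $s_0$ by $\int_0^{s_0}\omega_x=H$. For $s\le s_0$,
\[
I(\phi_sx)\ge\omega_x(s)I(\phi_sx)=I(x)-\int_0^s\omega_x>H .
\]
So $\int_0^\infty\omega_x(s)1_{\{I>H\}}(\phi_sx)\,ds\ge H$. Using~\eqref{eq-Kac} with $\chi=\lambda$ and $\psi=1_{\{I>H\}}$,
\[
\mu(M_L\cap\{I>2H\})\le L^2H^{-1}\mu(I>H)\ll L^2r^{1+\kappa}.
\]

Next take $\psi=\vr^{-4}1_{\{\vr\ge1/t\}}$. By (ii), $\int\psi\,d\mu\ll\log t$. By~\eqref{eq-Kac} and Markov's inequality, the second factor in $Q(x)$ exceeds $\frac12c_0r^{-1-\kappa}$ on a subset of $M_L\cap\Omega$ of measure $O(L^2r^{1+\kappa}\log t)$. Outside these two sets, $r^2Q\le c_0$.
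\end{proof}

\section{Proof of Theorem~\ref{thm-S1}}\label{sec-S1}

In this section $L=\Lambda=t^{1/16}$. Fix a lift of each element of $\cC$. Choose an element at random according to $\mu$, and choose $x,x'$ independently in its lift according to normalised Liouville measure. Each of $x,x'$ projects to a point with law $\mu$, and
\begin{equation}\label{eq-cond}
\int(\Pi g)\,W\,d\mu=\E[g(x)W(x')].
\end{equation}
Independently, choose $a,b,a',b'$ uniformly in $[t+1,2t]$.

Let $E$ be the event that both $y=x$ and $y=x'$ have the following properties:
\begin{itemize}
\item $y\in\Omega$, the orbit of $y$ is defined for all time, and $y,-y,\phi_{-n}y\in M_L$;
\item $\omega_{\phi_{-n}y}(n)\le t^{-4P}$;
\item $y$ and $\phi_{3n}y$ are interior.
\end{itemize}
By (iv), \eqref{eq-Omega}, \eqref{eq-pad} and Proposition~\ref{prop-omega}, $E$ has probability $1-O(t^{-\beta})$.

On $E$ we have $Q\le9t^6$ at $\pm y$ and at $\phi_{-n}y$. So these vectors are $2\eps_0$-good, and hence $L^4\eps_1$-good. As $d(x,x')\le\eps_1$, Proposition~\ref{prop-swap} applies with $r=\eps_1$.

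\begin{prop}\label{prop-cell}
On the event $E$:
\begin{itemize}
\item[(a)] $z$ and $z'$ lie in the cell containing $x$ and $x'$;
\item[(b)] $|g(z)-g(x)|+|W(z)-W(x')|\ll t^{-\eta}$;
\item[(c)] $\cR\le1+Ct^{-3/8}$.
\end{itemize}
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop-stable}(a) to $(-x',-\phi_\tau z)$. Since $|\tau|\le2\eps_1$,
\begin{equation}\label{eq-past}
d(\phi_sz,\phi_sx')\le CtL^4\eps_1\le\eps_0/t,\qquad -t\le s\le0 .
\end{equation}
The vectors $\phi_{-n}x$ and $\phi_{-n}x'$ lie in the same lifted element of $\cP_0$, so $d(\phi_{-n}z,\phi_{-n}x)\le2\eps_0$. Both $\phi_{-n}x$ and $\phi_{-n}z$ reach $q$ at time $b+n\le3t$. Proposition~\ref{prop-stable} therefore applies to this pair as well, and gives
\begin{equation}\label{eq-fut}
d(\phi_sz,\phi_sx)\le C\eps_0t^{1-4P}\le\eps_1/t,\qquad 0\le s\le t .
\end{equation}

Since $x$ and $x'$ are interior, \eqref{eq-fut} gives $z\in\cP_1(x)$ and \eqref{eq-past} gives $\phi_{-n}z\in\cP_0(\phi_{-n}x')$. This proves (a) for $z$, and $z'$ is symmetric.

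If $g=f\circ\phi_{3n}$, then $g(z)=g(x)$ by~\eqref{eq-fut}, because $\phi_{3n}x$ is interior. The other statements in (b) follow from~\eqref{eq-past}, \eqref{eq-fut} and H\"older continuity.

For (c), apply Proposition~\ref{prop-stable}(b) to $(\phi_{-n}x,\phi_{-n}z)$. On the time interval $[-n,n]$ we have $\zeta\ll\eps_0t^2$ and $\|K\|,\|\tilde K\|\ll t^2$, so $\|\tilde K-K\|\ll\eps_0t^3$. The frame along $\gamma_z$ differs by $O(\eps_0t^3)$ from the parallel frame that agrees with it at time $0$. Hence, in parallel frames, the curvature matrices differ by $O(\eps_0t^5)$ on $[-n,n]$.

Use Proposition~\ref{prop-S}(b) with $\ell=n$ in both time directions. The matrices defining $\Delta(z)$ and $\Delta(x)$ differ by $O(1/n)$, and the second of them is at least $L^{-2}$. So $\Delta(z)/\Delta(x)\le1+CL^2/n$, and likewise for $\Delta(z')/\Delta(x')$. Now (c) follows from Proposition~\ref{prop-swap}(c).
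\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-S1}]
On each cell, the law of the pair of marked segments is a constant multiple of $\nu\times\nu$. On $E$, the exchange keeps the marked vectors in that cell, fixes $b,b'$, and sends $a,a'$ into $[t,2t+1]$. Enlarging the range of $a,a'$ in this way multiplies the mass by $1+O(1/t)$. By Remark~\ref{rmk-push} and Proposition~\ref{prop-cell}(c), the law of the projection of $z$, restricted to $E$, is at most $(1+Ct^{-3/8})\mu$.

This measure has mass $1-O(t^{-\beta})$, so it is within $O(t^{-\beta})$ of $\mu$ in total variation. Using Proposition~\ref{prop-cell}(b),
\[
\int gW\,d\mu=\E[1_Eg(z)W(z)]+O(t^{-\beta})=\E[g(x)W(x')]+O(t^{-\beta}).
\]
By~\eqref{eq-cond}, this is the assertion.
\end{proof}

\section{Proof of Theorem~\ref{thm-S2}}\label{sec-S2}

In this section we take
\[
r=t^{-\eps},\qquad L=r^{-\kappa/20},\qquad \Lambda=(L^4r)^{-1/6},\qquad \delta=r^{1/2},
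\]
where $\kappa=1/(12A)$, and $\eps>0$ is small in terms of $\beta'$ and $m$. Note that $r=L^{-240A}$. So $\Lambda\ge L$, and Remark~\ref{rmk-loc} applies on $\{\vr\ge1/(2L)\}$ at all scales up to $L^6r$.

Define $F^\pm=\delta^{-1}\int_0^\delta g^\pm\circ\phi_s\,ds$. Then
\begin{equation}\label{eq-F}
|F^\pm|\le1,\qquad |F^+-F^-|_1\le t^{-\beta'},\qquad |F^\pm\circ\phi_s-F^\pm|\le2|s|/\delta .
\end{equation}

\begin{prop}\label{prop-circle}
Let $x_\theta$ be a random great circle. Uniformly in $\theta\in[0,\pi]$ and $\sigma\in[0,1]$,
\[
\E\,|F^+(\phi_\sigma x_0)-F^+(\phi_\sigma x_\theta)|\ll L^{-1/A}.
\]
\end{prop}

\begin{proof}
Let $E_*$ be the event that the circle lies in $M_{L/2}$. By (iv), its complement has probability $O(L^{-1/A})$.

Put $j=\lceil2\pi/r\rceil$. On $E_*$, let $y_0=x_0$ and $y_j=x_\theta$. For $0<i<j$, choose $y_i$ independently according to normalised Liouville measure on $B(x_{i\theta/j},r^2)$. Then
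\[
d(y_i,y_{i+1})\le r,\qquad d(\pi y_i,\pi y_{i+1})\le2r^2,
\]
and $\pm y_i\in M_L$ by Proposition~\ref{prop-S}(c). By Remark~\ref{rmk-loc}, the law of $y_i$ restricted to $E_*$ is at most $C\mu$. At least one of $y_i,y_{i+1}$ is chosen in a ball, so their joint law is at most $Cr^{-4m-2}\mu\times\mu$.

Fix $i$, and write $x=y_i$, $x'=y_{i+1}$. Let $E_i\subset E_*$ be the event that each of $\pm x,\pm x'$ lies in $\Omega$, is $L^4r$-good, and satisfies $\omega(n)\le t^{-4P}$. By Lemma~\ref{lem-tail}, Proposition~\ref{prop-omega} and~\eqref{eq-Omega}, the probability of $E_*\setminus E_i$ is
\begin{equation}\label{eq-bad}
O\bigl(L^2(L^4r)^{1+\kappa}\log t+L^2n^{-1}\log t\bigr)=O(r^{1+\kappa/2}).
\end{equation}

On $E_i$, lift $x,x'$ to nearby points of $\tilde M$. Choose $a,b,a',b'$ independently and uniformly in $[t+1,2t]$, and perform the exchange. All four marked vectors are within $L^6r$ of each other, which is below the injectivity radius. So the exchange is well defined and injective on these pairs in $M$. By Remark~\ref{rmk-push} and Proposition~\ref{prop-swap}(c), the law of $z$ restricted to $E_i$ is at most $CL^{6m}r^{-4m-2}\mu$. Hence by~\eqref{eq-F}, if $\eps$ is small enough,
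\begin{equation}\label{eq-1}
\E\bigl[1_{E_i}\bigl(|F^+-F^-|(\phi_\sigma z)+|F^+-F^-|(\phi_\sigma x')\bigr)\bigr]\ll L^{6m}r^{-4m-2}t^{-\beta'}\le r^2 .
\end{equation}

The base points of $x$ and $x'$ are within $2r^2$, so Proposition~\ref{prop-swap}(b) gives $|\tau|\ll L^5r^2$. Therefore
\begin{equation}\label{eq-2}
|F^-(\phi_\sigma z)-F^-(\phi_{\sigma+\tau}z)|\ll L^5r^{3/2}.
\end{equation}

By Proposition~\ref{prop-stable}(a), both $d(\phi_uz,\phi_ux)$ and $d(\phi_{\tau-u}z,\phi_{-u}x')$ are at most $\eps_1/t$ for $n-2\le u\le t$. Let $s\in[\sigma,\sigma+\delta]\subset[0,2]$. It follows that $g^+(\phi_sz)=g^+(\phi_sx)$ whenever $\phi_{s+2n}x$ is interior, and that $g^-(\phi_{s+\tau}z)=g^-(\phi_sx')$ whenever $\phi_{s-n}x'$ is interior. Averaging over $s$,
\begin{equation}\label{eq-3}
\E\bigl[1_{E_i}\bigl(|F^+(\phi_\sigma z)-F^+(\phi_\sigma x)|+|F^-(\phi_{\sigma+\tau}z)-F^-(\phi_\sigma x')|\bigr)\bigr]\ll1/t .
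\end{equation}

Combining \eqref{eq-bad}--\eqref{eq-3},
\[
\E\bigl[1_{E_*}|F^+(\phi_\sigma y_i)-F^+(\phi_\sigma y_{i+1})|\bigr]\ll r^{1+\kappa/2}.
\]
The sum over the $O(1/r)$ values of $i$ is $O(r^{\kappa/2})=O(L^{-1/A})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-S2}]
Let $u(p)$ be the average of $F^+$ over the unit sphere at $p\in N$. Write $\approx$ for equality up to an error $O(L^{-1/A})$ in $L^1(\mu)$, as functions of $x$.

Two independent unit vectors at the same point are distributed as $(x_0,x_\theta)$ with an independent random angle $\theta$. So Proposition~\ref{prop-circle} with $\sigma=0$ gives $F^+(x)\approx u(\pi x)$. Next use the proposition with $\theta=\pi$. Since $\phi_\sigma(-x)=-\phi_{-\sigma}x$,
\[
u(\pi\phi_\sigma x)\approx F^+(\phi_\sigma x)\approx F^+(-\phi_{-\sigma}x)\approx u(\pi\phi_{-\sigma}x).
\]
By invariance of $\mu$,
\begin{equation}\label{eq-u}
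\int|u(\gamma_x(\sigma))-u(\gamma_x(0))|\,d\mu(x)\ll L^{-1/A},\qquad 0\le\sigma\le2 .
\end{equation}

Let $s>0$ be small. Consider balls $B\subset N$ of radius $s^{A+1}$ centred in $\{\vr\ge s/C_0\}$. By Remark~\ref{rmk-loc}, their volumes are comparable to a fixed power of $s$. Polar coordinates and~\eqref{eq-u} give
\[
\int_{2B}\int_{2B}|u(p)-u(q)|\,dp\,dq\ll L^{-1/A}.
\]
So the mean oscillation of $u$ on $B$ is $O(s^{-C}L^{-1/A})$. The same bound holds for the difference of the means of $u$ on two such balls whose centres are within $s^{A+1}$.

The set $\{\vr\ge s\}$ is covered by $O(s^{-C})$ of these balls centred in it. By (iii), any two of them are joined by a chain of $O(s^{-A-1})$ balls. Hence there is a constant $u_0\in[-1,1]$ with $\int_{\{\vr\ge s\}}|u-u_0|\ll s^{-C}L^{-1/A}$, where the exponent $C$ depends only on $A$ and $m$. By (ii),
\[
\Bigl|F^+-\int F^+\,d\mu\Bigr|_1\ll s^{-C}L^{-1/A}+s^4 .
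\]
Taking $s$ to be a small negative power of $L$, the right-hand side is a negative power of $t$.

Finally, $\int F^+\,d\mu=\int g^+\,d\mu$. Also $|W\circ\phi_{-s}-W|\le k\delta^\eta$ for $0\le s\le\delta$, so that $\int g^+W\,d\mu=\int F^+W\,d\mu+O(\delta^\eta)$. This completes the proof.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm-an}}\label{app-an}

Let $N$ be as in Theorem~\ref{thm-an} and take $\vr\equiv1$. Only (iv) needs proof. In a parallel frame along $\gamma_x$, define
\[
f(x)=\det\int_0^{1/4}K(s)\,ds,\qquad \Sigma=\{f=0\}.
\]
The function $f$ is real analytic on $M$, and $h\ge cf$. We have $x\in\Sigma$ exactly when some parallel unit normal field satisfies $KE=0$ on $[0,\frac14]$, and hence on $\R$ by analyticity. So $\Sigma$ is flow invariant, and $\Sigma\ne M$ since $N$ has rank one. If $\Sigma$ is empty there is nothing to prove.

We use two standard facts from~\cite{BM}. By the \L ojasiewicz inequality, $f\ge c\,d(\cdot,\Sigma)^{C}$. By the uniformization theorem, a compact analytic set of dimension $j$ is the image of a compact $j$-dimensional manifold under an analytic map. It is therefore covered by $O(s^{-j})$ balls of radius $s$.

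The last step in the next proof follows the use of holonomy in Ballmann's proof of rank rigidity~\cite{Ballmann}.

\begin{prop}
The set $\Sigma$ has codimension at least two in $M$.
\end{prop}

\begin{proof}
Suppose not. Let $\Sigma_0$ be the set of points near which $\Sigma$ is an analytic hypersurface. It is nonempty, flow invariant, and of finite area.

For $x\in\Sigma_0$, a unit conormal to $\Sigma_0$ annihilates the flow direction. So it has the form $\xi\mapsto\langle J_x(0),\xi_v\rangle-\langle J_x'(0),\xi_h\rangle$, where $\xi_h,\xi_v$ are the horizontal and vertical parts of $\xi$, and $J_x$ is a normal Jacobi field. The flow preserves the Wronskian and the volume. Hence the Jacobian of $\phi_s:\Sigma_0\to\Sigma_0$ at $x$ is $(|J_x(s)|^2+|J_x'(s)|^2)^{1/2}$.

It follows that $\int_{\Sigma_0}|J_x(s)|$ is bounded in $s\in\R$. By convexity and Fatou's lemma, $|J_x|$ is constant for almost every $x$. Then $|J_x'|^2+K(J_x)=0$. By continuity, $J_x'(0)=0$ for all $x\in\Sigma_0$. In other words, all horizontal vectors are tangent to $\Sigma_0$.

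Fix $x\in\Sigma_0$. Its parallel transport along an analytic path stays in $\Sigma_0$ for a short time, and so it stays in $\Sigma$ throughout, because $f$ is analytic. Smooth paths are $C^1$ limits of analytic paths with the same initial point. So $\Sigma$ contains every parallel translate of $x$.

The Berger--Simons theorem~\cite{Simons} states that the holonomy group of a complete, simply connected, irreducible manifold is transitive on the unit sphere, unless the manifold is a symmetric space of rank at least two. Having rank one, $\tilde N$ is neither such a space nor a product. Hence $\Sigma=M$, a contradiction.
\end{proof}

Consequently $\mu(d(\cdot,\Sigma)<2s)\ll s^2$. A great circle that comes within $s$ of $\Sigma$ has an arc of length $2s$ within $2s$ of $\Sigma$. By Markov's inequality this happens with probability $O(s)$. All other great circles satisfy $h\ge cs^C$. This proves (iv) for large $A$, and Theorem~\ref{thm-an} follows from Theorem~\ref{thm-main}.

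\section{Proof of Theorem~\ref{thm-WP}}\label{app-WP}

As in~\cite{BMW}, let $N$ be a finite manifold cover of $\mathcal M_{g,n}$. Its universal cover is Teichm\"uller space. H\"older observables lift to $N$, so it suffices to check (i)--(iv) there. Let $\vr$ be the minimum of $1$ and the distance to the boundary of the metric completion. Let $\sys(X)$ be the length of the shortest closed geodesic on the hyperbolic surface $X$; it is bounded above. We use the following known results.

\begin{itemize}
\item[(W1)] Teichm\"uller space is negatively curved, geodesically convex and CAT(0)~\cite{Tromba,W86,W87,BMW}.
\item[(W2)] The function $\vr$ is comparable to $\sys^{1/2}$, and the sets $\{\vr\ge s\}$ are compact. The volume of $\{\vr<s\}$ is $O(s^4)$. The injectivity radius of $N$ is bounded below by a constant times a power of $\vr$. See~\cite{BMW}.
\item[(W3)] For disjoint or equal simple closed geodesics of bounded length, the length functions satisfy $\langle\nabla\ell_\alpha^{1/2},\nabla\ell_\beta^{1/2}\rangle=\delta_{\alpha\beta}/(2\pi)+O(\ell_\alpha^{3/2}\ell_\beta^{3/2})$~\cite{W08}.
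\item[(W4)] The curvature tensor satisfies $\|\nabla^jR\|\ll\sys^{-1-j/2}$ for $j=0,1,2$. Harmonic Beltrami differentials satisfy $|\nu|_\infty\ll\sys^{-1/2}|\nu|_2$. See~\cite{W17}.
\item[(W5)] Up to a normalising constant, the curvature tensor on harmonic Beltrami differentials $\nu_i$ is $R_{i\bar jk\bar l}=(\nu_i\bar\nu_j,\nu_k\bar\nu_l)+(\nu_i\bar\nu_l,\nu_k\bar\nu_j)$, in the sign convention of~\cite{W86}; see also~\cite{Tromba}. Here $(f_1,f_2)=\iint\mathcal G(z,w)f_1(z)f_2(w)$, and $\mathcal G$ is the kernel of the positive operator $2(2-\Delta_X)^{-1}$ on $X$.
\end{itemize}

Conditions (i) and (ii) follow from (W1), (W2) and (W4).

For (iii), fix a small $\ell_0>0$, so that closed geodesics of length at most $2\ell_0$ are disjoint. Choose a smooth cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\ell_0]$ and to $0$ beyond $2\ell_0$. By (W3), the vector field $\sum_\alpha\chi(\ell_\alpha)\nabla\ell_\alpha^{1/2}$ is bounded, and it increases $\ell_\alpha^{1/2}$ at a definite rate whenever $\ell_\alpha\le\ell_0$. So each point flows into the compact set $\{\sys\ge\ell_0\}$ in bounded time, with increasing systole. Any two points of this set are joined by a path of bounded length within a fixed compact set. This proves (iii).

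For (iv) we need a polynomial lower bound for $K$. Such a bound is due to Wolpert~\cite{W19}, and we include a short proof.

\begin{prop}
$K_x(e)\ge c\sys^C$ for all orthonormal pairs $(x,e)$.
\end{prop}

\begin{proof}
Represent the pair by $\nu_1,\nu_2$ with $|\nu_i|_2=1$ and $\operatorname{Re}\int\nu_1\bar\nu_2=0$. Put $f=\operatorname{Im}(\nu_1\bar\nu_2)$ and $\Psi(z,w)=|\nu_1(z)\nu_2(w)-\nu_2(z)\nu_1(w)|^2$. By (W5), $K_x(e)$ is a fixed positive multiple of
\[
2(|\nu_1|^2,|\nu_2|^2)+2(\nu_1\bar\nu_2,\nu_2\bar\nu_1)-4\operatorname{Re}(\nu_1\bar\nu_2,\nu_1\bar\nu_2)
=8(f,f)+\iint\mathcal G\Psi .
\]
The operator in (W5) fixes constants, so $(f,f)\ge(\int f)^2/\operatorname{Area}(X)$. This suffices if $(\int f)^2\ge\frac12$.

Otherwise $\iint\Psi=2-2(\int f)^2\ge1$. Remove from $X$ a horocyclic neighbourhood of each cusp, of area $c\sys$, and call the remainder $X'$. By (W4), $\iint_{X'\times X'}\Psi\ge\frac12$ when $c$ is small. By the thick--thin decomposition, $X'$ has diameter $O(\log(2+1/\sys))$. The kernel $\mathcal G$ is a sum over deck transformations of the corresponding positive kernel on the hyperbolic plane, so $\mathcal G(z,w)\ge ce^{-2d(z,w)}$. Hence $\mathcal G\ge c\sys^C$ on $X'\times X'$.
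\end{proof}

Thus $h\ge c\vr^C$, so $M_L$ contains every unit vector based in $\{\vr\ge CL^{-c}\}$. Together with (W2), this proves (iv). Theorem~\ref{thm-WP} now follows from Theorem~\ref{thm-main}.

\end{document}
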